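# Monge–Ampère duality for Bergman spaces and the push-forward on Grauert tubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hardy spaces of two strictly pseudoconvex fillings of a contact manifold are related by a Fredholm operator, whose index is computed using subelliptic Spin$_{\mathbb C}$ Dirac operators. We show that if the fillings are joined by a smooth solution of the homogeneous Monge–Ampère equation, then there is a canonical comparison that is *invertible*. The Bergman spaces of the two domains are dual to one another under the inner product of the domain halfway between them. As a consequence, the Bergman kernel satisfies a reflection principle whose range is sharp. A limiting case shows that fibre integration of holomorphic top forms on a Grauert tube is an isomorphism for every radius, with inverse given by the Bergman kernel of the tube of half the radius. For sufficiently thin tubes, this isomorphism was conjectured by Boutet de Monvel and Guillemin and proved by Epstein and Melrose.

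## Introduction

Let $Y$ be a compact contact manifold. A strictly pseudoconvex filling of $Y$ defines a Szegő projector. If $\mathcal S,\mathcal S'$ are two such projectors, then $\mathcal S':\operatorname{Im}\mathcal S\to\operatorname{Im}\mathcal S'$ is Fredholm, see [8, 12]. The boundary value problems introduced by Epstein in [9] lead, in [10], to a formula for its index.

Weinstein [25] places this in a larger problem, that of relating the Hilbert spaces defined by two polarizations of $Y$. A vanishing index allows such spaces to be identified. It does not show that any natural operator does the job.

The classical instance is a Grauert tube. Let $M$ be a compact, oriented, real analytic Riemannian manifold of dimension $n$. Suppose that its adapted complex structure exists on $\{v\in TM:|v|<R\}$, and let $X_\epsilon=\{|v|<\epsilon\}$. The push-forward $\Pi_\epsilon$ integrates a holomorphic $n$-form on $X_\epsilon$ over the fibres of $X_\epsilon\to M$. It compares the complex and real polarizations of the cosphere bundle.

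Boutet de Monvel and Guillemin [6, 13] showed that operators of this kind are Fredholm, and conjectured invertibility for thin tubes. Epstein and Melrose [11] proved this by analyzing the $\bar\partial$-Neumann problem in the limit $\epsilon\to0$. Their theorem is the link between Weinstein's index for Fourier integral operators and the relative index, see [25]. The companion theorem of Boutet de Monvel [5] on the Poisson kernel is also confined to thin tubes.

We prove that
$$\Pi_\epsilon:\ \{\text{holomorphic $n$-forms in }H^s(X_\epsilon)\}\longrightarrow H^{s+\frac{n+1}{4}}(M)\tag{1}$$
is an isomorphism for **every** $\epsilon<R$ and $s\ge0$. The new ingredient is the exact identity
$$\int_M(\Pi_\epsilon\omega)\,\bar\eta=i^{n^2}\int_{X_{\epsilon/2}}\omega\wedge\bar\eta ,\tag{2}$$
which shows that $\Pi_\epsilon$ is positive. Positivity gives injectivity, and the relative index theorem then gives surjectivity. No small parameter enters into (2), and we do not use [11].

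The identity is a limiting case of a general one. Let $X_t=\{u<t\}$, where $u$ is a smooth solution of the homogeneous Monge–Ampère equation with strictly pseudoconvex level sets. Let $A_t$ be the space of square integrable holomorphic $n$-forms on $X_t$. If $a+b=2c$, then the inner product of $A_c$ extends to a perfect pairing
$$A_a\times A_b\longrightarrow\mathbb C.\tag{3}$$
It follows that the Bergman kernel of $X_c$ continues analytically to $X_a\times X_b$. For domains with real analytic boundary, continuation of the Bergman kernel a short distance past the boundary is known, see [17, 3]. Our result reaches as far as the Monge–Ampère foliation does. We also show that the spaces $A_t$ have a common Riesz basis. In Zakharyuta's theory of Hilbert scales [26], which applies much more generally, the corresponding estimates involve an arbitrarily small loss in $t$.

When $M$ is a compact group or a symmetric space, identities related to (2) follow from harmonic analysis, see Lassalle [18] and Hall [15]. Lempert and Szőke [22] treat the vertical polarization as a degenerate member of a family of adapted complex structures, and we adopt this point of view.

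In Section 1 we describe the geometric setting and list the results that we quote. The identities are proved in Section 2. In Section 3 we establish (3) and the reflection principle, and in Section 4 we prove that (1) is an isomorphism. Section 5 treats common bases.

## 1. Background on Monge–Ampère collars and Szegő projectors

Throughout, $X$ is a connected Stein manifold of dimension $n\ge2$ carrying a nowhere vanishing holomorphic $n$-form $\Omega$. Let $u:X\to\mathbb R$ be continuous, and let $I$ be an open interval. Put
$$X_t=\{u<t\},\qquad Y_t=\{u=t\},\qquad\theta=-du\circ J.$$
We call $(u,I)$ a *Monge–Ampère collar* if:

1. for $t\in I$, the set $X_t$ is nonempty and relatively compact;
2. on $u^{-1}(I)$, the function $u$ is smooth, $du\ne0$, and each $Y_t$ is strictly pseudoconvex;
3. $(d\theta)^n=0$ on $u^{-1}(I)$.

The pluricomplex Green function of a smooth, strictly convex domain is an example [20]. A strictly pseudoconvex domain with real analytic boundary has such a collar on both sides of its boundary [2].

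The kernel of $d\theta$ is a complex line, complementary to $\ker du\cap\ker\theta$. Let $\nu$ be the vector field in this kernel with $du(\nu)=1$ and $\theta(\nu)=0$. Then $du(J\nu)=0$ and $\theta(J\nu)=1$.

**Lemma 1.** *The fields $\nu$ and $J\nu$ commute. The maps $\Phi_{s+it}=\exp(s\nu)\exp(tJ\nu)$ preserve $\theta$ and $du$, and their orbits $\zeta\mapsto\Phi_\zeta(y)$ are holomorphic.*

*Proof.* By Cartan's formula, both fields preserve $\theta$ and $du$. These two forms determine $J\nu$, so $[\nu,J\nu]=0$. Along an orbit we have $\partial_t=J\partial_s$. ∎

Thus $\Phi_s:Y_t\to Y_{t+s}$ is a contact transformation preserving $\mu=\theta\wedge(d\theta)^{n-1}$. We use these maps to identify all the $Y_t$ with a single contact manifold $Y$. The maps $\Phi_\zeta$ also preserve
$$\varpi=d\theta+du\wedge\theta,$$
which is a positive $(1,1)$-form.

The Grauert tubes of the introduction form a collar, with $u(v)=|v|$ and $I=(0,R)$. We use the following facts from [14, 21]:

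- The function $u^2$ is strictly plurisubharmonic.
- The field $\nu$ is the unit radial field.
- Up to sign, $u\theta$ is the canonical one-form of $TM\simeq T^*M$.

In particular, the fibres of $\pi:TM\to M$ are Lagrangian for a Kähler form, and so are totally real. Since $M$ is oriented, the canonical bundle is topologically trivial, and $\Omega$ exists by the Oka principle.

We give $A_t$ the inner product
$$(\omega,\eta)_t=i^{n^2}\int_{X_t}\omega\wedge\bar\eta.$$
As $u$ is plurisubharmonic on the collar, the standard approximation theorems apply [16]. If $t\le a$ belong to $I$, then the forms holomorphic near $\overline X_a$ are dense in $A_t$.

Let $\mathcal S_t$ be the Szegő projector of $Y_t$ on $L^2(Y,\mu)$, and put $\mathcal H^s_t=\mathcal S_tH^s(Y)$. We quote three results.

**(a) Poisson operators** [4]. Let $\mathcal P_t$ be harmonic extension to $X_t$ for a Kähler metric. It maps $\mathcal H_t^{s-1/2}$ isomorphically onto the holomorphic functions in $H^s(X_t)$. In the coordinates $(y,r)\mapsto\Phi_{-r}(y)$, its principal symbol kernel is $e^{-r\lambda_t(y,\xi)}$. Here $\lambda_t$ is homogeneous of degree one and $\operatorname{Re}\lambda_t>0$.

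Suppose that we integrate $\mathcal P_th$ in $r$, against either a smooth function or a second Poisson operator. The result is a classical pseudodifferential operator on $Y$ applied to $h$. Its principal symbol is found by integrating the symbol kernels over $r>0$.

**(b) Szegő projectors** [7, 6]. The operator $\mathcal S_t$ is an elliptic Fourier integral operator with complex phase. The real points of its canonical relation form the diagonal of the symplectic cone
$$\Sigma=\{\tau\theta_y:\ y\in Y,\ \tau>0\}\subset T^*Y.$$
It also belongs to $\Psi^0_{1/2,1/2}(Y)$. Hence, if $Q$ is classical of order $m$, then $[\mathcal S_t,Q]$ has order $m-\frac12$.

If $Q$ is elliptic, then $\mathcal S_tQ:\mathcal H_t^s\to\mathcal H_t^{s-m}$ is Fredholm. Its index is zero if the symbol of $Q$ is homotopic, through elliptic symbols, to a positive one.

**(c) The relative index** [12, 10]. Let $\mathcal S,\mathcal S'$ be the Szegő projectors of two Stein fillings of $Y$. Then $\mathcal S':\mathcal SH^s\to\mathcal S'H^s$ is Fredholm for every $s$. Its index is that of the Spin$_{\mathbb C}$ Dirac operator on the closed manifold obtained by gluing the two fillings.

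Now fix $[b,a]\subset I$, and put $c=(a+b)/2$. Choose $\delta>0$ with $b-2\delta\in I$. For $t\in[b,a]$, choose a smooth family of diffeomorphisms $g_t:(-\infty,c]\to(-\infty,t]$ such that $g_c$ is the identity and
$$g_t(r)=r\quad\text{for }r\le b-2\delta,\qquad g_t(r)=r+t-c\quad\text{for }r\ge c-\delta.$$
These define diffeomorphisms
$$F_t:\overline X_c\to\overline X_t,\qquad F_t(z)=\Phi_{g_t(u(z))-u(z)}(z),\tag{4}$$
which equal $\Phi_{t-c}$ near the boundary and are the identity on $X_{b-2\delta}$.

**Lemma 2.** *For $t,t'\in I$, the operator $\mathcal S_{t'}:\mathcal H^s_t\to\mathcal H^s_{t'}$ has index zero.*

*Proof.* Choose $[b,a]$ containing $t$ and $t'$. The structures $F_t^*J$ are a smooth family of Stein structures on $\overline X_c$ with a fixed contact boundary. The topological index in (c) is therefore independent of $t$ and $t'$. It is zero when $t=t'$. ∎

## 2. The basic identities

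Let $X^-$ denote $X$ with the complex structure $-J$. If $\omega$ and $\eta$ are holomorphic $n$-forms, then
$$\Theta=\operatorname{pr}_1^*\omega\wedge\operatorname{pr}_2^*\bar\eta$$
is a holomorphic form of top degree on an open subset of $X\times X^-$. It is therefore closed.

The inner product of $\omega$ and $\eta$ is an integral of $\Theta$ over a piece of the diagonal. We move this piece in such a way that its boundary travels along holomorphic curves.

**Lemma 3.** *Let $\Psi(y,s)=(\Phi_sy,\Phi_{-s}y)$, where $y\in Y_c$ and $c\pm s\in I$. Then $\Psi^*\Theta=0$.*

*Proof.* By Lemma 1,
$$d\Psi(\partial_s)=(\nu,-\nu),\qquad d\Psi(J\nu)=(J\nu,J\nu).$$
The second vector is the image of the first under the complex structure $(J,-J)$. A form of type $(2n,0)$ is complex multilinear and alternating. It therefore vanishes on any collection of vectors containing these two. Since $\partial_s$ and $J\nu$ belong to a frame of the $2n$-dimensional domain of $\Psi$, the lemma follows. ∎

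Using the maps (4), define
$$\langle\omega,\eta\rangle_{a,b}=i^{n^2}\int_{X_c}F_a^*\omega\wedge F_b^*\bar\eta .\tag{5}$$
By the Cauchy–Schwarz inequality, this is a bounded sesquilinear form on $A_a\times A_b$.

**Proposition 1.** *If $\omega\in A_a$ and $\eta\in A_c$, then $\langle\omega,\eta\rangle_{a,b}=(\omega,\eta)_c$.*

*Proof.* By density, we may assume that both forms are holomorphic near $\overline X_a$. Pull $\Theta$ back to $\overline X_c\times[0,a-c]$ by the map
$$(z,s)\mapsto(F_{c+s}z,F_{c-s}z),$$
and apply Stokes' theorem. The face $Y_c\times[0,a-c]$ contributes nothing, by Lemma 3. The remaining two faces give the two sides of the identity. ∎

As $A_c$ is dense in $A_b$, the pairing (5) does not depend on the choice of the maps $F_t$.

In a Grauert tube the smaller domain can be shrunk all the way to $M$. We normalize the push-forward by requiring that
$$\int_M(\Pi_\epsilon\omega)\,\alpha=i^{n^2}\int_{X_\epsilon}\omega\wedge\pi^*\alpha$$
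for every smooth $n$-form $\alpha$ on $M$. Thus $\Pi_\epsilon\omega(x)$ is the integral of $\omega$ over the fibre at $x$, multiplied by a fixed fourth root of unity.

**Proposition 2.** *Let $0<\epsilon<R$. Then (2) holds for all $\omega\in A_\epsilon$ and $\eta\in A_{\epsilon/2}$.*

*Proof.* Both sides are continuous, so we may assume that $\omega$ and $\eta$ are holomorphic near $\overline X_\epsilon$. Put $r=\epsilon/2$. Pull $\Theta$ back by the smooth map
$$(v,s)\mapsto\big((r+s)v,\,(r-s)v\big),\qquad |v|\le1,\quad 0\le s\le r.$$
On the face $|v|=1$, for $s<r$, this is the map of Lemma 3 with $y=rv$. Hence this face contributes nothing.

The face $s=0$ gives $\int_{X_r}\omega\wedge\bar\eta$. On the face $s=r$, the second component of the map is $\pi(v)$, so this face gives $\int_{X_\epsilon}\omega\wedge\pi^*(\bar\eta|_M)$. By Stokes' theorem the two integrals are equal. ∎

## 3. Duality and the reflection principle

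**Theorem 1.** *Let $(u,I)$ be a Monge–Ampère collar, let $[b,a]\subset I$, and put $c=(a+b)/2$. Then*
$$\omega\longmapsto\langle\omega,\cdot\,\rangle_{a,b}\tag{6}$$
*is an isomorphism from $A_a$ onto the space of bounded antilinear functionals on $A_b$. In particular, a form $\omega\in A_c$ extends to an element of $A_a$ if and only if there is a constant $C$ such that*
$$|(\omega,\eta)_c|\le C\|\eta\|_b\qquad\text{for all }\eta\in A_c.$$

*Proof.* Suppose that $\omega$ belongs to the null space of (6). Taking $\eta=\omega$ in Proposition 1 gives $(\omega,\omega)_c=0$. Every component of $X_a$ meets $X_c$, so $\omega=0$. It therefore suffices to show that (6) is Fredholm of index zero.

We reduce to the boundary. Write
$$\omega=(\mathcal P_ah)\,\Omega,\qquad \eta=(\mathcal P_bk)\,\Omega,$$
with $h\in\mathcal H_a^{-1/2}$ and $k\in\mathcal H_b^{-1/2}$. Near $Y_c$, define a smooth function $\kappa$ by
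$$i^{n^2}F_a^*\Omega\wedge F_b^*\bar\Omega=\kappa\,du\wedge\mu .$$
By (a), we have
$$\langle\omega,\eta\rangle_{a,b}=(Qh,k)_{L^2(Y)},$$
where $Q$ is classical of order $-1$, with principal symbol
$$\kappa\int_0^\infty e^{-r(\lambda_a+\bar\lambda_b)}\,dr=\frac{\kappa}{\lambda_a+\bar\lambda_b}.\tag{7}$$

We claim that $\kappa$ does not vanish on $Y_c$. At a zero of $\kappa$ there would be a nonzero complex vector $Z$, of type $(0,1)$ for $F_a^*J$ and of type $(1,0)$ for $F_b^*J$. Near $Y_c$, both $F_a$ and $F_b$ preserve $\varpi$. Hence $\varpi$ is a positive $(1,1)$-form for both structures, and $-i\varpi(Z,\bar Z)$ would be both negative and positive. This proves the claim.

The same argument applies to each pair $(c+s,c-s)$ with $0\le s\le a-c$, and $\kappa>0$ when $s=0$. The denominator in (7) has positive real part. Thus the symbol of $Q$ is elliptic and is homotopic to a positive symbol.

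The antidual of $\mathcal H_b^{-1/2}$ is $\mathcal H_b^{1/2}$. With this identification, (6) becomes $\mathcal S_bQ:\mathcal H_a^{-1/2}\to\mathcal H_b^{1/2}$. Now
$$\mathcal S_bQ=(\mathcal S_bQ)\,\mathcal S_b+\mathcal S_b[\mathcal S_b,Q].$$
The last term has order $-\frac32$, and so is compact. The first is the composition of
$$\mathcal S_b:\mathcal H_a^{-1/2}\to\mathcal H_b^{-1/2}\qquad\text{and}\qquad\mathcal S_bQ:\mathcal H_b^{-1/2}\to\mathcal H_b^{1/2}.$$
These have index zero by Lemma 2 and (b), respectively. Hence (6) is an isomorphism.

The final assertion follows from Proposition 1 and the density of $A_c$ in $A_b$. ∎

Let $B_t(z,w)$ be the Bergman kernel of $X_t$ with respect to the volume form $i^{n^2}\Omega\wedge\bar\Omega$.

**Theorem 2.** *With $a,b,c$ as above, $B_c(z,w)$ extends to $X_a\times X_b$ as a function holomorphic in $z$ and antiholomorphic in $w$. There is a constant $C$ such that*
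$$C^{-1}B_b(w,w)\le\|B_c(\cdot,w)\,\Omega\|_a^2\le C\,B_b(w,w)\qquad\text{for all }w\in X_b.\tag{8}$$
*In particular, $B_c$ does not extend to a neighborhood of $\overline X_a\times\overline X_b$.*

*Proof.* For $w\in X_b$, the antilinear functional $k\Omega\mapsto\overline{k(w)}$ on $A_b$ has norm $B_b(w,w)^{1/2}$. It depends antiholomorphically on $w$. By Theorem 1 it is represented by a form $\omega_w\in A_a$ of comparable norm, which also depends antiholomorphically on $w$.

Proposition 1 gives $(\omega_w,k\Omega)_c=\overline{k(w)}$ for all $k\Omega\in A_c$. Hence $\omega_w=B_c(\cdot,w)\,\Omega$ on $X_c$. This gives the extension and (8).

The last statement holds because $B_b(w,w)$ is unbounded near $Y_b$. ∎

**Corollary 1.** *In a Grauert tube with $2r\le R$, the Bergman kernel of $X_r$ continues analytically to $\{(z,w):|z|+|w|<2r\}$.*

*Proof.* This set is the union of the products $X_a\times X_b$ with $a,b>0$ and $a+b=2r$. Theorem 2 and the Hermitian symmetry of $B_r$ give an extension to each product. The intersection of any two products is connected and contains $M\times M$, so the extensions agree. ∎

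## 4. The push-forward on Grauert tubes

In this section $Y$ is the unit sphere bundle of $M$, with projection $p:Y\to M$. We write $p_*$ for integration over its fibres. Each covector in $\Sigma$ is the pullback of a covector on $M$. This defines a homogeneous symplectomorphism $\chi:\Sigma\to T^*M\setminus0$.

We need the theorem of Boutet de Monvel [5] for a single, arbitrarily small radius. Proofs are given in [27, 19, 24].

**(d) The Poisson kernel.** For small $\delta>0$, the function $e^{-\delta\sqrt\Delta}f$ extends holomorphically to $X_\delta$. Its boundary value defines an isomorphism
$$P_\delta:H^s(M)\to\mathcal H_\delta^{s+(n-1)/4}$$
for every $s$. The operator $P_\delta$ is an elliptic Fourier integral operator with complex phase, of order $-(n-1)/4$. The real points of its canonical relation form the graph of $\chi^{-1}$.

**Lemma 4.** *Let $Q$ be an elliptic, classical pseudodifferential operator of order $-1$ on $Y$. For any $\epsilon\in(0,R)$, the composition $p_*Q\mathcal S_\epsilon P_\delta$ is an elliptic pseudodifferential operator on $M$, of order $-(n+1)/2$.*

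*Proof.* The operator $p_*$ is an elliptic Fourier integral operator of order $-(n-1)/4$. Its canonical relation takes $(y,p^*\xi)$ to $(p(y),\xi)$. We apply the composition theorem of Melin and Sjöstrand [23, §7]. At real points the intermediate covectors are uniquely determined by $\chi$, so only transversality needs to be checked.

At a point of $\Sigma$, write $T(T^*Y)=T\Sigma\oplus N$, where $N$ is the symplectic complement of $T\Sigma$. For each $t$, the Hamilton vectors of the symbols of the tangential Cauchy–Riemann operators of $Y_t$ span a Lagrangian subspace $\ell_t\subset N\otimes\mathbb C$. By strict pseudoconvexity these subspaces are definite, all with the same sign.

The coisotropic cone $p^*T^*M$ contains $\Sigma$. Its null directions form a real Lagrangian subspace $\ell_0\subset N$.

The tangent space to each of the three canonical relations is the sum of a graph in the $T\Sigma$ directions and a normal part. The normal parts are:

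- $\ell_\delta$ for $P_\delta$;
- $\ell_\epsilon\oplus\bar\ell_\epsilon$ for $Q\mathcal S_\epsilon$;
- $\ell_0\otimes\mathbb C$ for $p_*$.

The compositions are therefore transversal provided that
$$\ell_\delta\cap\bar\ell_\epsilon=0\qquad\text{and}\qquad\ell_\epsilon\cap(\ell_0\otimes\mathbb C)=0.$$
The first condition holds because the two subspaces are definite of opposite signs. The second holds because the associated Hermitian form vanishes on $\ell_0\otimes\mathbb C$.

It follows that the composition is a Fourier integral operator with complex phase and nonvanishing principal symbol. Its order is
$$-\tfrac{n-1}{4}-1-\tfrac{n-1}{4}=-\tfrac{n+1}{2}.$$
The real points of its canonical relation fill the diagonal of $T^*M\setminus0$. The relation is therefore equivalent to the complexified diagonal, and the operator is pseudodifferential. ∎

**Theorem 3.** *Let $M$ be a compact, connected, oriented, real analytic Riemannian manifold of dimension $n\ge2$, whose adapted complex structure exists on $\{|v|<R\}$. For every $0<\epsilon<R$ and $s\ge0$, the map (1) is an isomorphism. In particular, $\Pi_\epsilon$ is an isomorphism from the holomorphic $n$-forms smooth on $\overline X_\epsilon$ onto $\mathcal C^\infty(M)$. The inverse is the analytic continuation of*
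$$\Pi_\epsilon^{-1}f(z)=\Big(\int_M B_{\epsilon/2}(z,x)\,f(x)\,\overline{\Omega(x)}\Big)\,\Omega(z),\qquad z\in X_{\epsilon/2}.\tag{9}$$

*Proof.* Write $\omega=(\mathcal P_\epsilon h)\,\Omega$, with $h\in\mathcal H_\epsilon^{s-1/2}$, and put $Gh=\Pi_\epsilon\omega$.

The fibres are totally real, so $\Omega$ restricts to each of them as a nowhere vanishing form. We carry out the fibre integral in polar coordinates, radial variable first. By (a),
$$G=p_*Q+\text{a smoothing operator},$$
where $Q$ is classical of order $-1$. Its principal symbol is a nonvanishing function divided by $\lambda_\epsilon$, so $Q$ is elliptic.

Fix a small $\delta$ as in (d). By (d) and Lemma 2, the operator
$$L=\mathcal S_\epsilon P_\delta:\ H^{\sigma}(M)\longrightarrow\mathcal H_\epsilon^{s-1/2},\qquad\sigma=s-\tfrac{n+1}{4},$$
is Fredholm of index zero. By Lemma 4, $GL$ is a scalar elliptic pseudodifferential operator of order $-(n+1)/2$. On a manifold of dimension at least two, such an operator has index zero [1]. Hence
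$$GL:H^\sigma(M)\longrightarrow H^{s+\frac{n+1}{4}}(M)$$
is Fredholm of index zero.

The range of $L$ has a finite dimensional complement consisting of smooth functions, and $G$ takes these to smooth functions. Therefore $G$ is bounded from $\mathcal H_\epsilon^{s-1/2}$ to $H^{s+(n+1)/4}(M)$. As $L$ and $GL$ are Fredholm of index zero, so is $G$.

Now suppose that $\Pi_\epsilon\omega=0$. Proposition 2, with $\eta=\omega$, shows that $\omega$ vanishes on $X_{\epsilon/2}$, and hence on $X_\epsilon$. Thus $G$ is injective, and so is an isomorphism. Intersecting over $s$ gives the statement for smooth forms.

Formula (9) is the identity (2) with $\eta=B_{\epsilon/2}(\cdot,z)\,\Omega$. ∎

*Remark 1.* Ellipticity and a vanishing index do not suffice for invertibility. On a flat torus, with coordinates $z=x+iy$, insert the factor $e^{i\alpha\cdot y}$ into the fibre integral. The resulting operator is still Fredholm of index zero. It annihilates $dz_1\wedge\dots\wedge dz_n$ whenever $\int_{|y|<\epsilon}e^{i\alpha\cdot y}\,dy=0$.

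*Remark 2.* If $M$ is not orientable, apply the theorem to its orientation cover and restrict to forms invariant under the deck transformation. The push-forward is then an isomorphism onto the sections of the orientation bundle.

## 5. Common bases

For thin Grauert tubes, (d) describes the holomorphic functions on all the tubes in terms of the single operator $\sqrt\Delta$. Theorem 1 provides a substitute for this operator on any compact part of a Monge–Ampère collar. In particular, this applies to tubes of any radius.

**Theorem 4.** *Let $[b,a]\subset I$ and $c=(a+b)/2$. There are an orthonormal basis $\{e_j\}$ of $A_c$, contained in $A_a$, and numbers $\gamma_j\to\infty$, such that*
$$\{e^{-(t-c)\gamma_j}e_j\}$$
*is a Riesz basis of $A_t$ for every $t\in[b,a]$. The Riesz constants are independent of $t$.*

*Proof.* The restriction map $A_a\to A_c$ is compact and injective, with dense range. Hence there is an orthonormal basis $\{e_j\}$ of $A_c$ that is also an orthogonal basis of $A_a$. Define $\gamma_j$ by $\|e_j\|_a=e^{(a-c)\gamma_j}$.

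Finite sums $\omega=\sum\beta_je_j$ are dense in each $A_t$. For such a sum, put
$$|\omega|_t^2=\sum|\beta_j|^2e^{2(t-c)\gamma_j}.$$
We need to show that $|\cdot|_t$ is equivalent to $\|\cdot\|_t$, uniformly in $t$. For $t=a$ the two norms agree. For $t=b$, Theorem 1 and Proposition 1 give
$$\|\omega\|_b\asymp\sup_{\eta\in A_a}\frac{|(\eta,\omega)_c|}{\|\eta\|_a}=|\omega|_b.$$

Now let $b<t<a$, and let $\delta$ be as in (4). For $b\le\operatorname{Re}\zeta\le a$, define
$$f_\zeta\,\Omega=\sum\beta_je^{-(\zeta-t)\gamma_j}e_j,\qquad 
N(\zeta)=\int_{-\delta}^0\int_{Y_c}\big|f_\zeta(\Phi_{\zeta-c+s}\,y)\big|^2\,\mu(y)\,ds.$$
The function $N$ is bounded and continuous on this strip. It is subharmonic in the interior, by Lemma 1.

Since $\Phi$ preserves $\mu$, the quantity $N(\zeta)$ is the integral of $|f_\zeta|^2\,du\wedge\mu$ over the shell
$$\{\operatorname{Re}\zeta-\delta<u<\operatorname{Re}\zeta\}.$$
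By the mean value inequality and the maximum principle, this is uniformly comparable to $\|f_\zeta\Omega\|^2_{\operatorname{Re}\zeta}$.

We also have $|f_\zeta\Omega|_{\operatorname{Re}\zeta}=|\omega|_t$. Therefore $N\le C|\omega|_t^2$ on both edges of the strip, and hence throughout. Setting $\zeta=t$ gives
$$\|\omega\|_t\le C|\omega|_t.\tag{10}$$

For the opposite inequality, put $t'=2c-t$. Proposition 1, applied to the interval with endpoints $t$ and $t'$, gives
$$|(\omega,\eta)_c|\le C\|\omega\|_t\|\eta\|_{t'}.$$
The constant is uniform because the maps (4) form a compact smooth family. Taking the supremum over finite sums $\eta$, and using (10) at $t'$, we obtain
$$|\omega|_t=\sup_\eta\frac{|(\omega,\eta)_c|}{|\eta|_{t'}}\le C\|\omega\|_t.$$
This completes the proof. ∎

*Remark 3.* Our arguments require the two polarizations to be joined by a smooth Monge–Ampère foliation, and in this case the relative index is necessarily zero. We make no claim about pairs of fillings that are not joined in this way.
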